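\documentclass[twoside,leqno,11pt]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\mueff}{\mu_{\mathrm{eff}}}

\begin{document}

\title{\Large An unbalanced Thue--Siegel principle\\ and effective approximation beyond the binomial case\thanks{2020 Mathematics Subject Classification. 11J68, 11J86, 11D59}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a new form of the Thue--Siegel principle for algebraic numbers of large degree~$r$. If the Mahler measure is bounded, one approximation of bounded height at distance $\exp(-r^{1/2+\varepsilon})$ yields an effective irrationality exponent $o(r)$, and one at distance $\exp(-\varepsilon r)$ yields the exponent $O(\log r)$. From such an approximation, Bombieri's principle gives at best an exponent linear in~$r$. Baker's bound $O(\log r)$ for $\sqrt[r]{2}$ is thereby extended to large classes of non-binomial numbers, including the generalized Fibonacci constants and the numbers in Salem's construction. We deduce a lower bound for $n\log x-\log y$ with the sum of the heights in place of their product, for $(x,y)$ on a fixed algebraic curve and $x$ bounded away from the closed unit disc. We also solve effectively, in positive integers, a family of Thue equations whose degree is one of the unknowns. The proof uses an interpolation determinant with a much higher order of vanishing at the approximating point than at the algebraic point.
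\end{abstract}

\section{Effective Diophantine approximation on $\mathbf{P}^1$.}\label{sec:intro}

Throughout, $h$ is the absolute logarithmic Weil height and $H:=\exp h$. The absolute values $|\cdot|_v$ of a number field~$K$ are normalized so that $h(\alpha)=\sum_v\log^+|\alpha|_v$; see~\S\ref{sec:notation}. We write $\mueff(\theta)\le\kappa$ when there is an effectively computable $c>0$ with $|\theta-\beta|\ge cH(\beta)^{-\kappa}$ for all $\beta\in\Q$. For $\theta$ of degree $r\ge2$, Liouville's inequality gives $\mueff(\theta)\le r$. The stronger theorems of Thue, Siegel and Roth are ineffective.

Our main result converts one known approximation~$\alpha$ to~$\theta$, called the \emph{anchor}, into a bound on all the others.

\begin{theorem}\label{thm:main}
Suppose we are given:
\begin{itemize}
\item a number field $K$ with a place $v$;
\item an element $\theta\in\C_v$ algebraic over $K$, an integer $r\ge2$ and a real number $m$ with
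\[
[K(\theta):K]\le r,\qquad [K(\theta):K]\,h(\theta)\le m;
\]
\item an element $\alpha\in K$ and a real number $\lambda\in[1,r]$ with
\[
|\theta-\alpha|_v\le e^{-\lambda a},\qquad\text{where } a:=1+h(\alpha).
\]
\end{itemize}
Put
\begin{equation}\label{eq:kappa}
\kappa:=\frac r\lambda\left(1+\frac ma+\frac ra\cdot\frac{\log\lambda}{\lambda}\right).
\end{equation}
Then every $\beta\in K$ with $\beta\ne\theta$ satisfies
\begin{equation}\label{eq:main}
\log|\theta-\beta|_v\ \ge\ -1100\,\kappa\,\bigl(h(\beta)+4ra\bigr).
\end{equation}
\end{theorem}

To place this result, we recall what is known. Feldman~\cite{Feldman} proved that $\mueff(\theta)<r$ whenever $r\ge3$, but the saving is very small and depends on the field. Much more is known for binomial numbers. Baker's theory~\cite{BakerSharp} gives $\mueff(\sqrt[r]{2})\ll\log r$. Other routes to an exponent $o(r)$ for high order roots are the equivariant Thue--Siegel method~\cite{BombieriGm,BvdPV} and the dihedral method of Calegari, Dimitrov and Tang~\cite{CDT}. All three use the group law of $\mathbf{G}_m$. The authors of~\cite[\S1]{CDT} single out an effective form of Thue's theorem for non-binomial numbers as a longstanding problem, and that problem is our starting point.

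The closest earlier work is Bombieri's Thue--Siegel principle~\cite{BombieriDyson}, developed further with Mueller in~\cite{BombieriMueller}. It also starts from an anchor. In our notation, and up to absolute constants, it leads to the exponent
\begin{equation}\label{eq:bombieri}
\frac r\lambda\left(1+\frac ma+\frac ra\right).
\end{equation}
Bombieri's examples are the roots near~$t$ of $X^r-tX^{r-1}+1$, for which~\eqref{eq:bombieri} has the order $1+r/\log t$. This is bounded once $t$ is exponentially large in~$r$. For a fixed anchor, however, \eqref{eq:bombieri} is always $\gg r$. Theorem~\ref{thm:main} divides the responsible term $r/a$ by $\lambda/\log\lambda$. For the same trinomials it gives the order $1+\log r/\log t$.

The next theorem shows that a gap in a polynomial is enough to supply an anchor. Here $p\le\infty$ is a place of~$\Q$ and $\|\cdot\|$ is the usual absolute value on~$\C_p$, with $\C_\infty=\C$. We write $\ell(B)$ for the sum of the absolute values of the coefficients of an integer polynomial~$B$.

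\begin{theorem}\label{thm:gap}
Fix a nonzero $A\in\Z[X]$, an integer $D\ge1$ and $\delta>0$. There is an effectively computable $c=c(A,D,\delta)$ with the following property. Let $1\le g\le n$ be integers, let $b\ge1$, and let $B\in\Z[X]$ satisfy $\deg B\le n-g$ and $\ell(B)\le e^b$. Let $\theta\in\C_p$ be a root of $X^nA(X)+B(X)$ with $\|\theta\|\ge1+\delta$. Then every algebraic $\beta\in\C_p\smallsetminus\{\theta\}$ of degree at most~$D$ satisfies
\begin{equation}\label{eq:gap}
\log\|\theta-\beta\|\ \ge\ -c\,\frac ng\Bigl(b+\frac ng\log n\Bigr)\bigl(h(\beta)+n\bigr).
\end{equation}
\end{theorem}

For fixed $A$ and $B$ the exponent is $O(\log n)$, as in Baker's bound for $\sqrt[n]2$. This applies to the generalized Fibonacci constants and to the sequences of Salem numbers constructed in~\cite{Salem}; see~\S\ref{sec:examples}. We know of no earlier effective exponent $o(n)$ for these numbers. The polynomial need not be sparse. A single gap of length $n^{1/2+\varepsilon}$ gives the exponent $o(n)$, for an arbitrary tail~$B$ with bounded coefficients.

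Linear forms in logarithms do not reach these numbers directly. An approximation $\beta$ to $\theta$ makes $1-yx^{-n}$ small, for $x=\beta$ and $y=-B(\beta)/A(\beta)$. The standard lower bounds for this quantity~\cite{Waldschmidt} involve the product $h(x)h(y)$, which is quadratic in~$h(\beta)$. It is conjectured, in connection with $abc$, that such products can be replaced by sums; compare~\cite[\S1]{CDT}. We obtain a result of this kind when $x$ and $y$ are algebraically related.

\begin{theorem}\label{thm:sum}
Fix an irreducible $G\in\Z[X,Y]$ with $\deg_YG\ge1$, an integer $D\ge1$ and $\delta>0$. There is an effectively computable $c=c(G,D,\delta)$ with the following property. Let $x,y\in\C_p$ be algebraic of degree at most~$D$, with $G(x,y)=0$ and $\|x\|\ge1+\delta$. Then for every $n\ge2$ with $x^n\ne y$,
\[
\log\|1-yx^{-n}\|\ \ge\ -c\,\bigl(1+h(x)+h(y)\bigr)\log n.
\]
\end{theorem}

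Since this bound is uniform in~$n$, it applies to Thue equations of unknown degree. We record one example.

\begin{corollary}\label{cor:thue}
Let $F_k(x,y):=x^k-x^{k-1}y-\cdots-xy^{k-1}-y^k$. There is an effectively computable absolute constant~$c$ such that
\[
|F_k(x,y)|\ \ge\ \max(x,y)^{k-c\log k}
\]
for all $k\ge3$ and all positive integers $x,y$ with $x\ne2y$. Consequently, for each $M\in\Z$, the equation $F_k(x,y)=M$ has only finitely many solutions $(x,y,k)$ of this kind, and they can be effectively determined.
\end{corollary}

We do not solve the problem of~\cite{CDT} for all algebraic numbers. Theorem~\ref{thm:main} needs a good anchor. For example, we obtain nothing beyond Liouville for the root of $X^r-X-1$ near~$1$. Nor do we improve Baker's bound for $\sqrt[r]2$. The numerical constants have not been optimized.

\subsection{Notation.}\label{sec:notation}
Our reference for heights is~\cite[Ch.~1]{BombieriGubler}. For a place $w$ of~$K$, let $\C_w$ be the completed algebraic closure of~$K_w$, and let $\|\cdot\|_w$ extend the usual real or $p$-adic absolute value. We put $d_w:=[K_w:\Q_w]/[K:\Q]$ and $|\cdot|_w:=\|\cdot\|_w^{d_w}$ on all of~$\C_w$. We set $\epsilon_w:=d_w$ if $w$ is Archimedean and $\epsilon_w:=0$ otherwise, so that $\sum_w\epsilon_w=1$.

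Let $\theta$ have degree $d$ over~$K$, and let $\theta_1,\dots,\theta_d$ denote its $K$-conjugates in each~$\C_w$. Then
\begin{equation}\label{eq:heightsum}
\sum_w\sum_{j=1}^d\log^+|\theta_j|_w=d\,h(\theta).
\end{equation}
The product formula for $\prod_j(\theta_j-\beta)$ gives Liouville's inequality
\begin{equation}\label{eq:liouville}
\log|\theta-\beta|_v\ge-d\,\bigl(h(\beta)+\log2\bigr)-d\,h(\theta)\qquad(\beta\in K,\ \beta\ne\theta).
\end{equation}
The Mahler measure of a nonzero $f\in\Z[X]$ is at most $\ell(f)$. Hence, counting roots with multiplicity,
\begin{equation}\label{eq:mahler}
\sum_{\theta\in\C_p,\ f(\theta)=0}\log^+\|\theta\|\ \le\ \sum_{f(\theta)=0}h(\theta)\ \le\ \log\ell(f).
\end{equation}
All constants, including those implied by $\ll$, $\gg$ and $O$, are effectively computable.

\section{A two-point determinant bound.}\label{sec:det}

\subsection{Unequal orders of vanishing.}
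We work with polynomials $\Phi(x,y)$ of degree less than~$L$ in~$x$ and less than~$s$ in~$y$. As in Siegel's paper~\cite{Siegel}, $s$ is small and we differentiate only in~$x$. We take $T$ Taylor coefficients at each conjugate of $(\theta,\theta)$, and $U$ Taylor coefficients at $(\alpha,\beta)$. The outcome is the following inequality.

\begin{proposition}\label{prop:det}
Let $K,v,\theta,r,m$ be as in Theorem~\ref{thm:main}, with $\theta\notin K$. Let $\alpha,\beta\in K$ and $P,Q\ge0$ satisfy
\[
|\theta-\alpha|_v\le e^{-P},\qquad |\theta-\beta|_v\le e^{-Q}.
\]
Let $L,s,T,U$ be positive integers with
\begin{equation}\label{eq:range}
s\le r,\qquad T\le U,\qquad L\ge U+\frac{rT}s+rs.
\end{equation}
Then
\begin{equation}\label{eq:det}
\begin{aligned}
\min\{Q,\,(U-T)P\}\ \le\ {}&(L+s)(m+\log3)+rT\log\frac{eL}T\\
&+\frac UT\Bigl(L\bigl(h(\alpha)+\log2\bigr)+s\,h(\beta)\Bigr)+\Bigl(r+\frac UT\Bigr)\log(Ls).
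\end{aligned}
\end{equation}
\end{proposition}

\begin{remark}
The term $rT\log(eL/T)$ comes from binomial coefficients. It is paid at every conjugate of~$\theta$, although only one conjugate is close to~$\alpha$. If $U$ is comparable to~$T$, the gain $(U-T)P$ can exceed this term only when $P\gg r$. This is the threshold seen in~\eqref{eq:bombieri}.

The new point is that this term does not grow with~$U$. We may therefore take $U/T$ large, until the gain exceeds it. The cost of~$\alpha$ grows at the same rate as the gain, and it remains a small fraction of the gain if $La$ is a small fraction of~$TP$. The price is a factor $U/T$ in front of~$h(\beta)$.
\end{remark}

\subsection{An interpolation lemma.}
Write $\partial^{[i]}:=\frac1{i!}(\partial/\partial x)^i$. The following lemma is a version of Siegel's Wronskian argument, stated in terms of reduced bases.

\begin{lemma}\label{lem:interp}
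Let $\Omega$ be a field of characteristic zero. Let $\theta_1,\dots,\theta_d,\alpha\in\Omega$ be distinct, with $1\le d\le r$, and let $\beta\in\Omega$. Assume~\eqref{eq:range}. Then the $dT+U$ linear forms
\[
\Phi\mapsto(\partial^{[i]}\Phi)(\theta_j,\theta_j)\quad(0\le i<T,\ 1\le j\le d),\qquad
\Phi\mapsto(\partial^{[u]}\Phi)(\alpha,\beta)\quad(0\le u<U)
\]
are linearly independent on the space of $\Phi\in\Omega[x,y]$ with $\deg_x\Phi<L$ and $\deg_y\Phi<s$.
\end{lemma}

\begin{proof}
Let $V\subset\Omega[y]$ be the space of polynomials of degree less than~$s$. Put $f:=\prod_j(x-\theta_j)$ and
\[
\mathcal M:=\{\Phi\in V[x]\ :\ (x-\theta_j)^T\text{ divides }\Phi(x,\theta_j)\text{ for all }j\}.
\]
This is a free $\Omega[x]$-module of rank~$s$. By the Chinese remainder theorem, $\dim_\Omega V[x]/\mathcal M=dT$.

Choose a basis $\Phi_1,\dots,\Phi_s$ of $\mathcal M$ whose $x$-degrees $e_1\le\dots\le e_s$ have minimal sum. The leading coefficients of the $\Phi_i$ form a basis of~$V$, since a relation among them would let us lower one of the degrees. It follows that
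\begin{equation}\label{eq:reduced}
\deg_x\sum_iq_i(x)\Phi_i=\max_i\,(\deg q_i+e_i),\qquad
\sum_ie_i=\deg\det(\Phi_1,\dots,\Phi_s)=dT.
\end{equation}
We claim that
\begin{equation}\label{eq:es}
e_s\le rT/s+rs.
\end{equation}
Let $t$ be the largest index in $\{1,\dots,s-1\}$ with $e_{t+1}>e_t+d-1$, and let $t:=0$ if there is no such index. Then $e_s\le e_{t+1}+(d-1)(s-1)$, so it suffices to prove that $e_{t+1}\le rT/s$. For $t=0$ this follows from~\eqref{eq:reduced}.

Suppose that $t>0$, and let $\mathcal N$ be the submodule generated by $\Phi_1,\dots,\Phi_t$. The operator $f\,\partial/\partial x$ preserves $\mathcal M$ and raises degrees by at most $d-1$. By~\eqref{eq:reduced}, it sends each of $\Phi_1,\dots,\Phi_t$ into~$\mathcal N$. So the subspace $\mathcal N\otimes\Omega(x)$ of $V\otimes\Omega(x)$ is stable under~$\partial/\partial x$. The derivatives of the vectors in its reduced echelon basis lie in this subspace and have zero pivot coordinates, so they vanish. Hence $\mathcal N\otimes\Omega(x)=W\otimes\Omega(x)$ for a subspace $W\subset V$ of dimension~$t$. Since $\mathcal N$ is a direct summand of~$\mathcal M$, we have $\mathcal N=\mathcal M\cap W[x]$.

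Let $z$ be the number of indices $j$ for which all elements of $W$ vanish at~$\theta_j$. The polynomials in $V$ vanishing at these $z$ points include a subspace of dimension $t>0$, so $z\le s-t$. For each of the other indices~$j$, the map
\[
W[x]\to\Omega[x]/(x-\theta_j)^T,\qquad\Phi\mapsto\Phi(x,\theta_j),
\]
is surjective. The Chinese remainder theorem therefore gives $\dim_\Omega W[x]/\mathcal N=(d-z)T$. The leading coefficients of $\Phi_1,\dots,\Phi_t$ form a basis of~$W$, so this dimension also equals $e_1+\dots+e_t$. Subtracting from~\eqref{eq:reduced}, we find
\[
e_{t+1}+\dots+e_s=zT\le(s-t)T.
\]
Thus $e_{t+1}\le T\le rT/s$, and~\eqref{eq:es} is proved. In particular $e_s+U\le L$.

Because the leading coefficients of the $\Phi_i$ span~$V$, every class in $V[x]/\mathcal M$ has a representative of degree less than~$e_s$. So the first $dT$ forms are independent on our space. It remains to show that the last $U$ forms are independent on the elements of $\mathcal M$ of degree less than~$L$. Since $f^T\in\mathcal M$ and $f(\alpha)\ne0$, some basis element has $\Phi_i(\alpha,\beta)\ne0$. The elements $(x-\alpha)^u\Phi_i$, for $0\le u<U$, lie in $\mathcal M$ and have degree less than~$L$. On these elements, the last $U$ forms give a triangular matrix with nonzero diagonal.
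\end{proof}

\subsection{Proof of Proposition~\ref{prop:det}.}
Let $\theta_1,\dots,\theta_d$ be the conjugates of $\theta$ over~$K$. None of them equals~$\alpha$, because $\theta\notin K$. Put $N:=dT+U$. Consider the matrix whose columns are indexed by the monomials $x^ky^l$ with $0\le k<L$ and $0\le l<s$, and whose rows are
\begin{align*}
R_{j,i}&:=\Bigl(\tbinom ki\,\theta_j^{\,k-i+l}\Bigr)_{k,l}&&(1\le j\le d,\ 0\le i<T),\\
S_u&:=\Bigl(\tbinom ku\,\alpha^{k-u}\beta^{\,l}\Bigr)_{k,l}&&(0\le u<U).
\end{align*}
An entry with a vanishing binomial coefficient is understood to be zero. By Lemma~\ref{lem:interp}, this matrix has a nonzero $N\times N$ minor~$\Delta$. In particular $N\le Ls$. A permutation of the $\theta_j$ only permutes the rows, so $\Delta^2\in K^\times$. Thus $|\Delta|_w$ is well defined for each place $w$ of~$K$, and
\begin{equation}\label{eq:product}
\sum_w\log|\Delta|_w=0.
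\end{equation}

\emph{The general bounds.} For a row~$R$, write $|R|_w$ for the largest absolute value of its entries. Since $T\le L$, we have $\binom ki\le\sum_{i'\le T}\binom L{i'}\le(eL/T)^T$ for $i<T$. Also $\binom ku\le2^L$. Hence at every place~$w$,
\begin{align}
\log|R_{j,i}|_w&\le(L+s)\log^+|\theta_j|_w+\epsilon_wT\log(eL/T),\label{eq:rowR}\\
\log|S_u|_w&\le L\log^+|\alpha|_w+s\log^+|\beta|_w+\epsilon_wL\log2.\label{eq:rowS}
\end{align}
Expanding the determinant shows that $\log|\Delta|_w$ is at most $\epsilon_wN\log N$ plus the sum of the logarithms of the norms of the rows.

\emph{The saving at $v$.} In $\C_v$, number the conjugates so that $\theta_1=\theta$, and put $\sigma:=\theta-\alpha$. Without changing~$\Delta$, we replace each of the $T$ rows $R_{1,i}$ by
\[
R_i':=R_{1,i}-\sum_{u=i}^{U-1}\binom ui\sigma^{u-i}S_u.
\]
We use the identity $\binom ui\binom ku=\binom ki\binom{k-i}{u-i}$ and the expansion of $\theta^{k-i}=(\alpha+\sigma)^{k-i}$. The $(k,l)$ entry of $R_i'$ is zero for $k<i$, and for $k\ge i$ it equals
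\begin{equation}\label{eq:entry}
\binom ki\left[\theta^{k-i}(\theta^l-\beta^{\,l})+\beta^{\,l}\sum_{u=U}^{k}\binom{k-i}{u-i}\sigma^{u-i}\alpha^{k-u}\right].
\end{equation}
Put $\Theta:=\max(1,\|\theta\|_v)$ and $\eta:=\max\bigl(\|\theta-\beta\|_v,\|\sigma\|_v^{U-T}\bigr)$. Recall that $\|\sigma\|_v\le1$ and $\|\theta-\beta\|_v\le1$.

If $v$ is nonarchimedean, then $\|\alpha\|_v,\|\beta\|_v\le\Theta$, and the bracket in~\eqref{eq:entry} has absolute value at most $\Theta^{L+s}\eta$. If $v$ is Archimedean, then $\|\alpha\|_v,\|\beta\|_v\le2\Theta$ and $\|\theta^l-\beta^{\,l}\|_v\le(2\Theta)^l\|\theta-\beta\|_v$. The bracket then has absolute value at most
\[
\Theta^{k}(2\Theta)^l\eta+(2\Theta)^l(1+2\Theta)^{k}\eta\ \le\ (3\Theta)^{L+s}\eta.
\]
In both cases,
\begin{equation}\label{eq:rowR'}
\log|R_i'|_v\le(L+s)\log^+|\theta|_v+\epsilon_vT\log(eL/T)+(L+s)\log3-\min\{Q,(U-T)P\}.
\end{equation}

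\emph{Summation.} We use~\eqref{eq:rowR'} for these $T$ rows at~$v$, and~\eqref{eq:rowR} and~\eqref{eq:rowS} everywhere else. By~\eqref{eq:product} and~\eqref{eq:heightsum},
\begin{align*}
0\ \le\ {}&T(L+s)m+rT^2\log\frac{eL}T+U\Bigl(L\bigl(h(\alpha)+\log2\bigr)+s\,h(\beta)\Bigr)+N\log N\\
&+T(L+s)\log3-T\min\{Q,(U-T)P\}.
\end{align*}
Since $N\log N\le(rT+U)\log(Ls)$, division by~$T$ gives~\eqref{eq:det}.\qed

\section{Conclusion of the proof of Theorem~\ref{thm:main}.}\label{sec:conclusion}

Put
\[
\rho:=1+\frac ma+\frac{r\log\lambda}{\lambda a},\qquad\text{so that}\qquad\kappa=\frac{r\rho}\lambda\ge\rho\ge1\quad\text{and}\quad m\le a\kappa.
\]
Let $Q:=-\log|\theta-\beta|_v$. We may assume that $Q>0$.

Suppose first that $\theta\in K$, or that $192\rho>\lambda$. In either case $[K(\theta):K]\le192\kappa$. Then~\eqref{eq:liouville} gives $Q\le192\kappa(h(\beta)+1)+a\kappa$, which implies~\eqref{eq:main}.

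From now on we assume that $\theta\notin K$ and $192\rho\le\lambda$. We apply Proposition~\ref{prop:det} with $P:=\lambda a$ and
\[
J:=\lceil5\rho\rceil,\quad s:=\Bigl\lceil\frac{32r}\lambda\Bigr\rceil,\quad
T:=\max\Bigl\{s^2,\Bigl\lceil\frac{8s\,h(\beta)}{\lambda a}\Bigr\rceil\Bigr\},\quad
U:=JT,\quad L:=\Bigl\lfloor\frac{\lambda T}8\Bigr\rfloor.
\]
Since $192\le\lambda\le r$, we have
\[
5\rho\le J\le6\rho\le\lambda/32,\qquad32\le s\le33r/\lambda\le r,\qquad T\ge1024.
\]
Each of the four numbers $U$, $rT/s$, $rs$ and $1$ is at most $\lambda T/32$. Therefore~\eqref{eq:range} holds. We also have $L+s\le\lambda T/6$.

Write $E:=\lambda aT$. The four terms on the right of~\eqref{eq:det} satisfy
\begin{align*}
(L+s)(m+\log3)&\le\frac E6\Bigl(\frac ma+\log3\Bigr)\le\frac{\rho E}5,\\
rT\log\frac{eL}T&\le rT\log\lambda\le\rho E,\\
J\Bigl(L\bigl(h(\alpha)+\log2\bigr)+s\,h(\beta)\Bigr)&\le J\Bigl(\frac E8+\frac E8\Bigr)\le\frac{3\rho E}2,\\
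(r+J)\log(Ls)&\le2r\log(\lambda T^2)\le rT\log\lambda\le\rho E.
\end{align*}
Their sum is less than $4\rho E$. On the other hand, $(U-T)P=(J-1)E\ge4\rho E$. So the minimum in~\eqref{eq:det} is~$Q$, and $Q<4\rho E$. Finally,
\[
E\le\lambda as^2+8s\,h(\beta)\le\frac{33r}\lambda\bigl(33ra+8h(\beta)\bigr).
\]
Hence $Q\le\kappa\,(1056\,h(\beta)+4356\,ra)$, which implies~\eqref{eq:main}.\qed

\medskip
Theorem~\ref{thm:main} does not require the anchor to have large height. As a result, it gives the following uniqueness statement for all algebraic numbers of small height. It may be compared with Bennett's theorem~\cite{Bennett} that a binomial Thue equation $|ax^r-by^r|=1$ has at most one solution in positive integers.

\begin{corollary}\label{cor:unique}
For each $\varepsilon\in(0,1]$ there is an effectively computable $c>0$ with the following property. If $\theta\in\C$ is algebraic of degree $r\ge1/c$ and $h(\theta)\le c$, then at most one $\beta\in\Q$ satisfies $|\theta-\beta|\le(eH(\beta))^{-\varepsilon r}$.
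\end{corollary}

\begin{proof}
Suppose that $\alpha\ne\beta$ are two solutions, with $h(\alpha)\le h(\beta)$. Then
\[
H(\alpha)^{-1}H(\beta)^{-1}\le|\alpha-\beta|\le2e^{-\varepsilon ra},
\]
so $\varepsilon ra\le2(1+h(\beta))$. We may assume $c\le\varepsilon$, and we apply Theorem~\ref{thm:main} with $\lambda=\varepsilon r$ and $m=cr$. This gives $\varepsilon r\le9900\kappa/\varepsilon$, where $\kappa\le\varepsilon^{-1}(1+cr+\varepsilon^{-1}\log r)$. That is impossible for $r\ge1/c$ when $c$ is small enough.
\end{proof}

\section{Polynomials with a gap.}\label{sec:gap}

\subsection{Proof of Theorem~\ref{thm:gap}.}
Constants here depend only on $A$, $D$ and~$\delta$. Let $q:=\deg A$, and let $a_0$ be the leading coefficient of~$A$. Put
\[
r:=n+q+1\ll n,\qquad m:=\log\bigl(\ell(A)+e^b\bigr)\ll b,\qquad\kappa':=\frac ng\Bigl(b+\frac ng\log n\Bigr).
\]
By~\eqref{eq:mahler}, these values of $r$ and $m$ are admissible in Theorem~\ref{thm:main} over any number field $K\subset\C_p$. We take $v$ to be the place induced by the inclusion, so that $1/[K:\Q]\le d_v\le1$.

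Let $c_1$ be a large constant. If $g\le c_1b$, then $r\ll\kappa'$ and $m\ll\kappa'$. In this case~\eqref{eq:gap} follows from~\eqref{eq:liouville} with $K=\Q(\beta)$.

Now let $g>c_1b$, so that also $g>c_1$. We have $\|a_0\|\ge1/|a_0|$ and
\[
\|A(\theta)\|=\|\theta^{-n}B(\theta)\|\le e^b(1+\delta)^{-g}.
\]
For $c_1$ large enough, it follows that
\[
\prod_{A(\alpha)=0}\|\theta-\alpha\|\le|a_0|\,e^b(1+\delta)^{-g}\le(1+\delta)^{-g/2}.
\]
Thus $q\ge1$, and some root $\alpha$ of $A$ satisfies
\begin{equation}\label{eq:anchor}
\|\theta-\alpha\|\le(1+\delta)^{-g/(2q)}.
\end{equation}
Take $K:=\Q(\alpha,\beta)$, which has degree at most~$qD$. We have $1\le a\le1+\log\ell(A)$. So $|\theta-\alpha|_v\le e^{-\lambda a}$ holds with $\lambda:=c_2g$, where
\[
c_2:=\min\Bigl\{1,\ \frac{\log(1+\delta)}{2q^2D\,(1+\log\ell(A))}\Bigr\}.
\]
If $c_1\ge1/c_2$, then $1\le\lambda\le n\le r$. The quantity~\eqref{eq:kappa} satisfies $\kappa\ll\kappa'$, and $ra\ll n$. Hence~\eqref{eq:main} gives~\eqref{eq:gap}.\qed

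\begin{remark}\label{rem:degree}
Let $A$ and $B$ be fixed and coprime, and let $n$ be large. Then $\theta\ne\alpha$. Comparing~\eqref{eq:anchor} with~\eqref{eq:liouville} shows that $\deg\theta\gg n$. So the exponent $O(\log n)$ is logarithmic in the actual degree of~$\theta$.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:sum}.}
Constants now depend only on $G$, $D$ and~$\delta$, and we may assume $\delta\le1$. Put $\mathcal H:=1+h(x)+h(y)$. We use the inequality $\bigl|\log\|z\|\bigr|\le[\Q(z):\Q]\,h(z)$ for algebraic $z\ne0$.

We may assume that $\|1-yx^{-n}\|<1/2$. Then $\|x\|^n\le2\|y\|$, and therefore
\begin{equation}\label{eq:nH}
n\ll n\log\|x\|\ll\mathcal H.
\end{equation}
So it suffices to prove that
\begin{equation}\label{eq:goal}
-\log\|x^n-y\|\le O(\mathcal H\log n).
\end{equation}

Put $d:=\deg_YG$ and $q:=\deg_XG$. The polynomial $G(x,Y)$ is nonzero, because $G$ is irreducible and $d\ge1$. Its roots therefore have height $\ll1+h(x)$. Thus, if $G(x,x^n)=0$ or if $n\le2q$, we have $h(x^n-y)\ll\mathcal H$, and~\eqref{eq:goal} follows.

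In the remaining case, write
\[
f(X):=G(X,X^n)=X^{dn}A(X)+B(X),
\]
where $A$ is the coefficient of $Y^d$ in~$G$. Then $f(x)\ne0$, $\ell(f)\le\ell(G)$, $\ell(B)\le\ell(G)$, and $\deg B\le dn-g$ with $g:=n-q>n/2$.

By~\eqref{eq:mahler}, only $O(1)$ roots $\theta$ of $f$ have $\|\theta\|\ge1+\delta/2$. For each of these, Theorem~\ref{thm:gap} and~\eqref{eq:nH} give $-\log\|x-\theta\|\le O(\mathcal H\log n)$. Each of the $O(n)$ other roots has $\|x-\theta\|\ge\delta/2$. The leading coefficient of $f$ is that of~$A$. Multiplying over all the roots, we obtain
\[
-\log\|f(x)\|\le O(\mathcal H\log n).
\]
Let $G_1(X,Y,Z):=(G(X,Y)-G(X,Z))/(Y-Z)\in\Z[X,Y,Z]$. Since $G(x,y)=0$, we have $f(x)=(x^n-y)\,G_1(x,x^n,y)$. By~\eqref{eq:nH}, $\log\|G_1(x,x^n,y)\|\le O(\mathcal H)$. This proves~\eqref{eq:goal}.\qed

\section{Irrationality measures: Examples.}\label{sec:examples}

\subsection{The generalized Fibonacci constants.}
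For $k\ge3$, let $\theta_k$ be the positive root of $X^k-X^{k-1}-\dots-X-1$. This polynomial is irreducible, and its other roots lie in the open unit disc~\cite{Brauer}. Its Galois group is the full symmetric group when $k$ is even or prime~\cite{Martin}.

\begin{theorem}\label{thm:fib}
For all $k\ge3$ and all $\beta\in\Q$,
\[
|\theta_k-\beta|\ \ge\ \bigl(e^{7k}H(\beta)\bigr)^{-6600\log k}.
\]
\end{theorem}

\begin{proof}
Multiplying the polynomial by $X-1$ gives $X^{k+1}-2X^k+1$. Hence $2-\theta_k=\theta_k^{-k}$. Also $1.8<\theta_3\le\theta_k<2$. Take
\[
K=\Q,\qquad r=k,\qquad m=\log2,\qquad\alpha=2,\qquad a=1+\log2.
\]
Since $\log1.8>a/3$, we may take $\lambda=k/3$. Then
\[
\kappa=3\Bigl(1+\frac{\log2}a\Bigr)+\frac9a\log\frac k3\le6\log k,
\]
and $4ra\le7k$. Theorem~\ref{thm:main} gives the result.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:thue}]
Suppose first that $x\le3y/2$. Then $x^2\le xy+y^2$, so
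\[
-F_k(x,y)\ge x^{k-3}y^3+\dots+y^k\ge\max(x,y)^{k-3}.
\]
Now let $x>3y/2$ and $x\ne2y$. Put $\xi:=x/y$ and $\zeta:=y/(2y-x)$. The point $(\xi,\zeta)$ lies on the curve $(2-X)Y=1$. Both of its coordinates have height at most $\log x$, and $x\ge2$. Moreover
\[
(x-y)F_k(x,y)=x^k(x-2y)+y^{k+1}=x^k(x-2y)\bigl(1-\zeta\xi^{-k}\bigr),
\]
and this is nonzero because $F_k$ is irreducible. Theorem~\ref{thm:sum} gives $|F_k(x,y)|\ge x^{k-c\log k}$.

Finally, suppose that $F_k(x,y)=M$. If $x=y=1$, then $k=1-M$. Otherwise $\max(x,y)\ge2$, and the inequality just proved bounds $k$ effectively in terms of~$M$. For each remaining~$k$ we have an irreducible Thue equation of degree at least~$3$. Its solutions are effectively bounded by Baker's theorem~\cite{BakerThue}.
\end{proof}

\subsection{Bombieri's trinomials.}

\begin{theorem}\label{thm:trinomial}
Let $r\ge6$ and $t\ge3$ be integers, and let $\theta$ be the root of $X^r-tX^{r-1}+1$ in $(t-1,t)$. Then
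\[
\mueff(\theta)\le40000\Bigl(1+\frac{\log r}{\log t}\Bigr).
\]
\end{theorem}

\begin{proof}
Take $K=\Q$ and $\alpha=t$, so that $a=1+\log t$. Since $\log(t+2)\le a$, we may take $m=a$ by~\eqref{eq:mahler}. We have $t-\theta=\theta^{1-r}$ and $\log\theta>\log(t-1)\ge a/4$. So we may take $\lambda=r/6$. Then $\kappa\le12+36\log r/\log t$, and Theorem~\ref{thm:main} applies.
\end{proof}

The exponent is therefore bounded as soon as $t$ is at least a fixed positive power of~$r$.

\subsection{Salem numbers.}
Let $A$ be the minimal polynomial of a Pisot number~$\alpha$, and assume that $A$ differs from $\pm A^*$, where $A^*(X):=X^{\deg A}A(1/X)$. Salem~\cite{Salem} showed that, for large~$n$, each of the polynomials $X^nA\pm A^*$ has a Salem number $\theta_n^\pm$ as a root, and that $\theta_n^\pm\to\alpha$. Theorem~\ref{thm:gap} and Remark~\ref{rem:degree} give
\[
\mueff(\theta_n^\pm)\ll_\alpha\log\deg\theta_n^\pm.
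\]
One such sequence comes from $X^n(X^3-X-1)+X^3+X^2-1$. Its member with $n=8$ is Lehmer's number.

\section*{Acknowledgments.}
The question studied here is taken from Calegari, Dimitrov and Tang~\cite{CDT}. The use of an anchor goes back to Thue and, in the present generality, to Bombieri~\cite{BombieriDyson}. The shape of the auxiliary polynomials and the idea behind Lemma~\ref{lem:interp} are Siegel's~\cite{Siegel}. Interpolation determinants are due to Laurent~\cite{Laurent}, and Corvaja~\cite{Corvaja} applied them to Roth's theorem. Very unequal orders at two points also occur in the theory of $G$-functions~\cite{BombieriG}. Our contribution is the choice $U\gg T$ in the Thue--Siegel setting, together with its consequences.

\end{document}
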